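# Liouville systems with arbitrary nonnegative coupling: compactness, degree, and existence in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Zhang proved a priori bounds, a degree formula, and existence in positive genus for Liouville systems whose coupling matrix is irreducible, invertible and strongly interacting. We remove these three hypotheses and the restriction on the genus. For every symmetric matrix with nonnegative entries, on every closed Riemann surface, the system is solvable for all masses outside an explicit closed set of codimension at least one. We also compute its Leray–Schauder degree.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemann surface of area $1$. Let $h_1,\dots,h_n\in C^1(M)$ be positive, and let $\rho\in\mathbb R^n_+=[0,\infty)^n$. Throughout, $A=(a_{ij})$ is symmetric with nonnegative entries; we exclude the trivial case $A=0$. We study

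$$\Delta_g u_i+\sum_{j=1}^n a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big)=0,\qquad \int_Mu_i=0,\qquad 1\le i\le n. \tag{1}$$

Let $\mathcal H$ be the space of mean-zero elements of $H^1(M)^n$, with the Dirichlet inner product $(\cdot,\cdot)$. Let $G$ denote both the mean-zero Green function and its operator. Put $\mathsf m(u)_i=\rho_ih_ie^{u_i}/\int h_ie^{u_i}$. Then (1) reads $u=AG\,\mathsf m(u)$. When the solutions are bounded, $d_\rho$ denotes the Leray–Schauder degree of $\mathrm{Id}-AG\,\mathsf m$ on a large ball of $\mathcal H$.

Vectors are ordered componentwise. For $\sigma\in\mathbb R^n_+$ put

$$|\sigma|=\sum_i\sigma_i,\qquad \Lambda(\sigma)=8\pi|\sigma|-\sigma\cdot A\sigma,\qquad q(\sigma)=\frac{\sigma\cdot A\sigma}{8\pi|\sigma|},\quad q(0)=0.$$

Let $\Gamma_N=\{q=N\}$ for integers $N\ge1$. For $I\subset\{1,\dots,n\}$, the vector $\sigma_I$ is obtained from $\sigma$ by setting the entries outside $I$ to zero.

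### Previous results

For $n=1$, compactness is due to Li [13], the degree formula to Chen and Lin [7], and existence in every genus to Djadli [10].

For systems, Lin and Zhang [14] assume:

* **(H1)** $A$ is also irreducible and invertible.
* **(H2)** $A^{-1}=(a^{ij})$ satisfies $a^{ii}\le0$, $a^{ij}\ge0$ for $i\neq j$, and $\sum_ja^{ij}\ge0$.

They prove a priori bounds off $\bigcup\Gamma_N$ and the formula

$$d_\rho=\frac{(1-\chi(M))\cdots(N-\chi(M))}{N!}\qquad\text{if }N<q(\rho)<N+1. \tag{2}$$

Their main theorem is the resulting existence statement in positive genus. The extensions to singular sources [11] and to $\rho\in\Gamma_N$ [1] keep (H1) and (H2).

On the sphere, (2) vanishes for $N\ge2$. Jevnikar and Moon [12] proved existence there for $A=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, when $\rho_1,\rho_2>8\pi k$ and $\rho_1+\rho_2<16\pi(k+1)$.

For general $A$, existence is known in the subcritical range, where $\Lambda(\rho_I)>0$ for all $I\ne\emptyset$ [8, 9, 17]. To my knowledge, no compactness, degree or existence theorem was known for general $A$ and supercritical $\rho$.

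### New results

Define

$$W=\{\sigma\in\mathbb R^n_+:\ \Lambda(\tau)\le0\text{ for some }\tau\ne0\text{ with }0\le\tau\le\sigma\},$$

$$X_k(\rho)=\{(\sigma^1,\dots,\sigma^k)\in W^k:\ \sigma^1+\dots+\sigma^k\le\rho\}.$$

If $\tau\neq0$ and $\Lambda(\tau)\le0$, then $|\tau|\ge c_0:=8\pi/\max a_{ij}$. Hence $W$ is closed, and $X_k(\rho)$ is a compact semialgebraic set, empty for $k>|\rho|/c_0$. Also $W+\mathbb R^n_+=W$.

Put $\xi(\sigma)=A\sigma-4\pi\mathbf 1=-\frac12\nabla\Lambda(\sigma)$, where $\mathbf 1=(1,\dots,1)$.

**Definition.** Consider a finite tree with root $o$, at least one edge, edge lengths $\ell_e>0$, and vertex masses $r^v\in\mathbb R^n_+$. Let $\sigma^e$ be the sum of the $r^v$ over the vertices beyond $e$, as seen from $o$. Put $\phi(v)=\sum_{e\subset[o,v]}\ell_e\,\xi(\sigma^e)$. The tree is *balanced* if:

* **(T1)** $\sigma^e\ne0$ and $\Lambda(\sigma^e)=0$ for every edge $e$;
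* **(T2)** $r^v_i>0$ implies $\phi_i(v)=\max_{v'}\phi_i(v')$.

Let $\Sigma_A$ be the set of total masses $\sum_vr^v$ of balanced trees. It depends only on $A$.

**Theorem 1.** *Let $A$ be any symmetric matrix with nonnegative entries, and let $M$ have any genus.*

**(a)** *$\Sigma_A$ is closed. Each set $\Sigma_A\cap\{|\rho|\le R\}$ is semialgebraic of dimension at most $n-1$, and meets every ray from the origin in finitely many points.*

**(b)** *The solutions of (1) are bounded in $C^1(M)$, uniformly for $\rho$ in compact subsets of $\mathbb R^n_+\setminus\Sigma_A$.*

**(c)** *For every $\rho\notin\Sigma_A$, system (1) has a solution.*

**(d)** *For every $\rho\notin\Sigma_A$,*

$$d_\rho=1+\sum_{k\ge1}(-1)^k\binom{\chi(M)}{k}\,\chi\big(X_k(\rho)\big). \tag{3}$$

The next theorem shows that this contains the results of [14] for closed surfaces, with the same exceptional set.

**Theorem 2.** *Suppose that*

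$$x\cdot Ax\le0\quad\text{whenever }\textstyle\sum_ix_i=0. \tag{C}$$

*Then $\Sigma_A=\bigcup_{N\ge1}\Gamma_N$, and (3) reduces to (2). In particular, (1) is solvable for all $\rho\notin\bigcup\Gamma_N$, including on the sphere. Hypotheses (H1) and (H2) imply (C).*

For $n=2$, (C) says $a_{11}+a_{22}\le2a_{12}$, whereas (H1) and (H2) require $\max(a_{11},a_{22})\le a_{12}$.

**Example: (2) fails in general.** Take $A=\left(\begin{smallmatrix}1&b\\b&1\end{smallmatrix}\right)$ with $0<b<\frac12$, and $\rho=(8\pi+s,8\pi+s)$ with $s>0$ small. By (a), $\rho\notin\Sigma_A$.

On $W$ we have $|\sigma|\ge8\pi$, with equality only at $8\pi e_1$ and $8\pi e_2$. Near $8\pi e_i$, the set $W$ coincides with $\{\sigma\ge0:\sigma_i\ge8\pi\}$. So $X_1$ is star-shaped, $X_2$ consists of two disjoint convex sets, and $X_3=\emptyset$. Hence $d_\rho=(1-\chi(M))^2$, while (2) would give $1-\chi(M)$.

We do not claim that blow-up occurs at every point of $\Sigma_A$.

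### Method

On a logarithmic scale, a blow-up sequence converges to a balanced tree. This gives (a) and (b) without any classification of entire solutions. For (c) and (d), we show that the low sublevels of the free energy have the cohomology of the space of vector measures that have an atom in $W$.

Several ideas are borrowed. The free energy is that of [9, 17]. Computing the degree from low sublevels follows Malchiodi [16], and our flow is a version of Lucia's [15]. The reduction in Section 4 is a form of Toland duality; a related reduction appears in [12]. Section 6 uses a simplicial resolution in the manner of Vassiliev, and a retraction onto a curve as in [2].

All homology and cohomology has coefficients in $\mathbb F_2$. For compact spaces we use Čech cohomology, which agrees with sheaf cohomology. *Acyclic* means having the cohomology of a point, so the empty set is not acyclic. For semialgebraic geometry see [3].

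## 2. Balanced trees

**Lemma 3.** *Let $T$ be a finite metric tree with root $o$. Let $\lambda$ be an $\mathbb R^n_+$-valued measure on $T$ of total mass $\rho$, not concentrated at $o$. Put*

$$T_x=\{y:x\in[o,y]\},\qquad\sigma(x)=\lambda(T_x),\qquad\phi(x)=\int_{[o,x]}\xi(\sigma(y))\,dy.$$

*Suppose that $\Lambda(\sigma(x))=0$ for almost every $x$, and that each $\lambda_i$ is carried by $\{\phi_i=\max\phi_i\}$. Then $\rho$ is the total mass of a balanced tree with at most $(4n+2)|\rho|/c_0$ edges.*

*Proof.* Replace $T$ by the convex hull of $o$ and $\operatorname{supp}\lambda$. Then $|\sigma|\ge c_0$ almost everywhere, so there are at most $|\rho|/c_0$ leaves other than $o$. Cutting at $o$ and at the branch points gives at most $2|\rho|/c_0$ segments.

On each segment $\sigma$ is nonincreasing. Since $a_{ij}\ge0$, each $\phi_i$ is concave there. Thus $\{\phi_i=\max_T\phi_i\}$ meets the segment in a closed interval, possibly empty. Subdivide at the endpoints of these intervals. This gives at most the stated number of edges. On each open edge $e$, for each $i$, one of the following holds:

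* $\phi_i\equiv\max\phi_i$, so $\xi_i(\sigma)=0$ almost everywhere on $e$;
* $\lambda_i(e)=0$, so $\sigma_i$ is constant on $e$.

If $e=(v,v')$, move the mass at $(1-\theta)v+\theta v'$ to $v$ and $v'$, in the proportions $1-\theta$ and $\theta$. The resulting $\sigma^e$ is the mean of $\sigma$ over $e$. Since $\xi$ is affine, $\phi$ is unchanged at the vertices, and (T2) holds.

For almost every $x\in e$, the alternative above gives

$$\Lambda(\sigma(x))-\Lambda(\sigma^e)=\big(\xi(\sigma^e)+\xi(\sigma(x))\big)\cdot\big(\sigma^e-\sigma(x)\big)=0.$$

This proves (T1). ∎

**Proof of Theorem 1(a).** Lemma 3 applies in particular to balanced trees. So finitely many combinatorial types produce all of $\Sigma_A\cap\{|\rho|\le R\}$. This set is semialgebraic by the Tarski–Seidenberg theorem.

To prove closedness, take a sequence of balanced trees of one type with convergent total masses. Scale each to total length $1$, pass to a subsequential limit, and contract the edges of length zero. Conditions (T1) and (T2) persist.

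For a balanced tree put $\gamma_i=\max_v\phi_i(v)$. Suppose that vectors $y^v$ satisfy $y^v_i=0$ whenever $r_i^v=0$. Then (T2) gives

$$\gamma\cdot\sum_vy^v=\sum_v\phi(v)\cdot y^v=\sum_e\ell_e\,\xi(\sigma^e)\cdot\sum_{v\text{ beyond }e}y^v. \tag{4}$$

Taking $y=r$ and using (T1), we get

$$\gamma\cdot\sum_vr^v=4\pi\sum_e\ell_e|\sigma^e|>0. \tag{5}$$

If a ray met $\Sigma_A\cap\{|\rho|\le R\}$ in infinitely many points, the intersection would contain an interval. By semialgebraic choice, after shrinking the interval, there would be a $C^1$ family of balanced trees of one type, with total masses $s\rho$, in which each $r^v_i(s)$ is either positive or identically zero. Taking $y=dr/ds$ in (4) gives

$$\gamma\cdot\rho=-\tfrac12\sum_e\ell_e\frac d{ds}\Lambda(\sigma^e)=0,$$

contrary to (5). In particular $\Sigma_A$ has empty interior, which gives the dimension bound. ∎

## 3. Compactness

The following proposition contains Theorem 1(b).

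**Proposition 4.** *Let $A^k\to A$ be real symmetric matrices, with entries of any sign, and let $\rho^k\to\rho\notin\Sigma_A$ in $\mathbb R_+^n$. Then every sequence $u^k$ of solutions of (1) with data $(A^k,\rho^k)$ is bounded in $C^1(M)$.*

*Proof.* We usually omit the index $k$, and we pass to subsequences freely. Write $\mu=\mathsf m(u)$ and $|\mu|=\sum\mu_i$, so that $u=A^kG\mu$. It suffices to bound $|\mu|$. Suppose instead that $\varepsilon=(\max|\mu|)^{-1/2}\to0$, and put $L=\log(1/\varepsilon)$.

*Step 1: selection of points.* We use the standard selection procedure. Let $x_1$ maximize $|\mu|$. Given $x_1,\dots,x_m$, put $d_m(x)=\min_ld(x,x_l)$. If $\max d_m^2|\mu|$ is bounded, stop. Otherwise arrange that it tends to infinity, and let $x_{m+1}$ be a maximum point.

Put $\varepsilon_l=|\mu(x_l)|^{-1/2}$, so $\varepsilon_l\to0$. For fixed $R$ and large $k$, the construction gives $|\mu|\le4\varepsilon_l^{-2}$ on $B(x_l,R\varepsilon_l)$. Thus $d_m^2|\mu|\le4R^2$ on this ball for $m\ge l$. It follows that $d(x_l,x_{l'})/(\varepsilon_l+\varepsilon_{l'})\to\infty$ for $l\ne l'$.

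Since $|\nabla_xG|\le C/d(x,y)$, we have $|\nabla u|\le C/\varepsilon_l$ on $B(x_l,\varepsilon_l)$. Hence these disjoint balls each carry $|\mu|$-mass at least $c>0$, with $c$ independent of $l$. The procedure therefore stops at some $m$.

Define $\theta(r)\in[0,1]$ by $\varepsilon^{\theta(r)}=\min\{1,\max\{\varepsilon,r\}\}$, and put $\delta(x)=\varepsilon^{\theta(d_m(x))}$. We have

$$|\mu|\le C\delta^{-2},\qquad\int_M\delta^{-2}\le CL. \tag{6}$$

*Step 2: the tree.* Let $t_{ll'}=\lim\theta(d(x_l,x_{l'}))$. The triangle inequality gives $t_{ll''}\ge\min(t_{ll'},t_{l'l''})$. Take $m$ copies of $[0,1]$, and identify $(l,s)$ with $(l',s)$ when $s\le t_{ll'}$. This gives a metric tree $T$ rooted at $s=0$.

Define $P:M\to T$ by $P(x)=(l,\theta(d(x,x_l)))$, where $x_l$ is the selected point nearest to $x$, with least index in case of a tie. We may assume that $P_*\mu\rightharpoonup\lambda$. Then $\lambda(T)=\rho$. Define $\sigma$ and $\phi$ as in Lemma 3.

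Call $s\in(0,1)$ *generic* if it differs from all $t_{ll'}$ and no point $(l,s)$ is an atom of $\lambda$. For such $s$ and large $k$,

$$B(x_l,\varepsilon^s)\subset P^{-1}(T_{(l,s)})\subset B(x_l,2\varepsilon^s).$$

Also $\sigma(l,\cdot)$ is continuous at $s$. Comparing with nearby generic values gives

$$\mu\big(B(x_l,\varepsilon^{s_k})\big)\to\sigma(l,s)\qquad\text{whenever }s_k\to s\text{ and }s\text{ is generic}. \tag{7}$$

By Step 1, $|\sigma(1,s)|\ge c$. So $\lambda$ is not concentrated at the root.

*Step 3: location of the mass.* We have $G(x,y)=\frac1{2\pi}\log\frac1{d(x,y)}+O(1)$. By (6), $|\mu|\le C\delta(x)^{-2}$ on $B(x,\delta(x)/2)$. Hence

$$\int_M\log\frac{d(x,y)+\delta(x)}{d(x,y)}\,|\mu(y)|\,dy\le C.$$

If $P(x)=(l,t)$, with $x_l$ nearest to $x$, then

$$\log\frac1{d(x,y)+\delta(x)}=L\min\{t,\theta(d(x_l,y))\}+O(1).$$

Consequently

$$G\mu(x)=\frac L{2\pi}\int_0^t\mu(B(x_l,\varepsilon^s))\,ds+O(1).$$

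Fix $i$ with $\rho_i>0$. By (7) and dominated convergence, there are constants $\gamma_i^k$ such that

$$\log\big(\delta(x)^2\mu_i(x)\big)=\frac L{2\pi}\big(\phi_i(P(x))-\gamma_i^k+o(1)\big)\quad\text{uniformly on }M. \tag{8}$$

If $s$ is generic and $d(x,x_l)=\varepsilon^s$, then $P(x)\to(l,s)$. So (6) and (8) give $\liminf\gamma_i^k\ge\max\phi_i$.

For $\eta>0$, let $U=\{\phi_i<\max\phi_i-\eta\}$. Then $\mu_i\le\varepsilon^{\eta/(4\pi)}\delta^{-2}$ on $P^{-1}(U)$ for large $k$. By (6), $\mu_i(P^{-1}U)\to0$. As $U$ is open, $\lambda_i(U)=0$. Thus $\lambda_i$ is carried by $\{\phi_i=\max\phi_i\}$. This is trivially true also when $\rho_i=0$.

*Step 4: the Pohozaev identity.* Fix $l$ and a generic $s$, and put $r=\varepsilon^s$. By (7), the ball $B(x_l,r/L)$ has mass $\sigma(l,s)+o(1)$, and $B(x_l,Lr)\setminus B(x_l,r/L)$ has mass $o(1)$.

Take a fixed isothermal chart near $\lim x_l$, translated so that $z(x_l)=0$. Let $Z$ be the vector field $\zeta(|z|/r)\,z$, where $\zeta$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The identity $\sum_i\int\operatorname{div}(\mu_iZ)=0$ and the symmetry of $A^k$ give

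$$\sum_i\int(\operatorname{div}Z+Z\cdot\nabla\log h_i)\,\mu_i+\frac12\sum_{i,j}a^k_{ij}\iint\mathcal K(x,y)\mu_i(x)\mu_j(y)=0,$$

where $\mathcal K=Z(x)\cdot\nabla_xG+Z(y)\cdot\nabla_yG$. In the chart,

$$\mathcal K(z,z')=-\frac1{2\pi}\frac{(Z(z)-Z(z'))\cdot(z-z')}{|z-z'|^2}+O(r).$$

Thus $\mathcal K$ is uniformly bounded. It equals $-\frac1{2\pi}+o(1)$ if both points lie in $B(x_l,r/L)$, and it is $O(1/L)$ if one point lies outside $B(x_l,Lr)$. Similarly, $\operatorname{div}Z$ is bounded and equals $2+o(1)$ on $B(x_l,r/L)$.

Passing to the limit gives $2|\sigma|-\frac1{4\pi}\sigma\cdot A\sigma=0$ for $\sigma=\sigma(l,s)$. That is, $\Lambda(\sigma(l,s))=0$.

Lemma 3 now gives $\rho\in\Sigma_A$, a contradiction. ∎

## 4. Morse theory for the free energy

If $\rho_i=0$, then $u_i$ is determined by the other components and does not enter their equations. Deleting such indices preserves solvability, $d_\rho$, the sets $X_k(\rho)$, and the condition $\rho\notin\Sigma_A$. If no nonzero matrix entry remains, (c) and (d) are trivial. So in Sections 4–6 we assume that all $\rho_i>0$, and we normalize $\int h_i=\rho_i$.

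Let $\mathcal P=\{\mu\in L^2(M)^n:\mu_i\ge0,\ \int\mu_i=\rho_i\}$, with the $L^2$ topology. Put $A_t=A+t\,\mathrm{Id}$ and

$$S(\mu)=\sum_i\int\mu_i\log\frac{\mu_i}{h_i},\qquad F_t(\mu)=S(\mu)-\frac12\sum_{i,j}(A_t)_{ij}\iint G(x,y)\mu_i(x)\mu_j(y).$$

Thus $S\ge0$ on $\mathcal P$, and $F_t(\mu)=S(\mu)-\frac12(A_tG\mu,G\mu)$. Let

$$Y(t,L)=\{\mu\in\mathcal P:F_t(\mu)<-L\}.$$

**Proposition 5.** *Let $\rho\notin\Sigma_A$. There are $t_0,b>0$ such that all inclusions among the sets $Y=Y(t,L)$ with $0\le t\le t_0$ and $L\ge b$ are homology isomorphisms. Their total homology is finite-dimensional, and $d_\rho=1-\chi(Y)$. If (1) has no solution, then $Y$ is acyclic.*

*Proof. Step 1: reduction to Hilbert space.* Choose $\kappa>0$ such that $Q=\kappa\,\mathrm{Id}-A$ is positive definite. By the Moser–Trudinger inequality, $K=G\circ\mathsf m:\mathcal H\to\mathcal H$ is smooth and compact. It is the gradient of the convex function $\sum\rho_i\log\int h_ie^{u_i}$.

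For $\theta\in[0,1]$, the map $\mathrm{Id}+\theta QK$ is therefore strongly monotone for the inner product $(Q^{-1}\cdot,\cdot)$. So it has an inverse $R_\theta$, which is Lipschitz uniformly in $\theta$ and, by the implicit function theorem, smooth in $(\theta,w)$. Write $R=R_1$.

For $|t|<\kappa$, define on $\mathcal H\times\mathcal P$

$$\mathcal L_t(w,\mu)=\frac{\|w\|^2}{2(\kappa+t)}-(w,G\mu)+\frac12(QG\mu,G\mu)+S(\mu).$$

This function is convex in each variable separately. Its minimum in $w$ is $F_t(\mu)$, attained at $w=(\kappa+t)G\mu$. Its minimum in $\mu$ is attained at $\bar\mu=\mathsf m(Rw)$, because

$$\mathcal L_t(w,\mu)-\mathcal L_t(w,\bar\mu)=\sum_i\int\mu_i\log\frac{\mu_i}{\bar\mu_i}+\frac12\big(QG(\mu-\bar\mu),G(\mu-\bar\mu)\big)\ge0.$$

The minimum value $J_t(w)$ has gradient

$$\nabla J_t(w)=\frac w{\kappa+t}-K(Rw),$$

so $J_t$ is smooth.

Straight-line homotopies to the minimizers show that the projections of $\{\mathcal L_t<-L\}$ onto $Y(t,L)$ and onto $\{J_t<-L\}$ are homotopy equivalences. These projections commute with the inclusions as $t$ and $L$ vary. It therefore suffices to treat the sublevels of $J_t$.

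A point $w$ is critical for $J_t$ exactly when $u=Rw$ solves $u=A_tKu$. Likewise, the zeros of the homotopy $w-(A+\theta Q)K(R_\theta w)$ are the points $u+\theta QKu$ with $u$ a solution of (1). These points are bounded, so $d_\rho$ is the degree of $\kappa\nabla J_0$ on a large ball.

*Step 2: the flow.* By Proposition 4, there are $t_0\in(0,\kappa)$ and $r>0$ such that all critical points of all $J_t$, $|t|\le t_0$, lie in the open ball $B_r\subset\mathcal H$.

Let $V(w)$ be the point of least norm on the segment $\{\nabla J_t(w):|t|\le t_0\}$. The field $V$ is locally Lipschitz away from $0$, and

$$(\nabla J_t,V)\ge\|V\|^2\qquad(|t|\le t_0). \tag{9}$$

Since $K\circ R$ is compact, $\|V\|$ has a positive lower bound on each bounded subset of $\mathcal H\setminus B_r$.

Take smooth radial cutoffs $\zeta_j$, $j=0,1$, equal to $1$ on $B_{r+j}$ and to $0$ outside $B_{r+j+1}$. By the Sard–Smale theorem, $\nabla J_0$ has arbitrarily small regular values $y$. If (1) has no solution, take $y=0$.

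For small $y$, the function $\tilde J=J_0-\zeta_0\,(y,\cdot)$ has gradient bounded away from zero on $B_{r+1}\setminus B_r$. It has finitely many critical points. They are nondegenerate, they lie in $B_r$, and $\sum(-1)^{\text{index}}=d_\rho$.

Choose $b$ larger than the suprema of $|\tilde J|$ and of all $|J_t|$, $|t|\le t_0$, on $\overline B_{r+2}$. Consider the flow

$$\dot w=-\frac{\tilde V}{1+\|\tilde V\|},\qquad\tilde V=\zeta_1\nabla\tilde J+(1-\zeta_1)V.$$

It decreases $\tilde J$, at a uniformly positive rate on each bounded set at positive distance from the critical points.

By (9), $J_{-t_0}$ never exceeds $\max\{b,J_{-t_0}(w(0))\}$ along a trajectory. Moreover, $J_{-t_0}-J_0$ is a positive multiple of $\|w\|^2$. Hence trajectories starting in a bounded set remain in a bounded set as long as $\tilde J$ stays above a given level.

These two properties replace the Palais–Smale condition in the deformation lemmas, and the Morse relations [6, Ch. I] hold for the pair $(\mathcal H,\{J_0<-b\})$. Its homology is thus finite-dimensional with Euler characteristic $d_\rho$, and it vanishes if there are no critical points. Since $\mathcal H$ is contractible, this gives the last two assertions for $(t,L)=(0,b)$.

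Finally, let $0\le t\le t_0$ and $L\ge b$. The sets $\{J_t<-L\}\subset\{J_{t_0}<-b\}$ miss $\overline B_{r+2}$, and both are forward invariant by (9). On every trajectory in the larger set, $J_0\to-\infty$. Otherwise the trajectory would be bounded, and $J_0$ would decrease at a fixed positive rate. Since $J_t\le J_0$, the flow carries every compact subset of the larger set into the smaller one. The inclusion is therefore a homology isomorphism. ∎

## 5. The cohomology of low sublevels

For a compact manifold $E$, let $\mathcal M(E)$ be the space of $\mathbb R^n_+$-valued measures on $E$ of total mass $\rho$, with the weak topology. It is compact, convex and metrizable. Put

$$\mathcal B(E)=\{\nu\in\mathcal M(E):\ \nu(\{p\})\in W\text{ for some }p\in E\}.$$

If $\nu^k\rightharpoonup\nu$ and $p_k\to p$, then $\nu(\{p\})\ge\limsup\nu^k(\{p_k\})$. Therefore

$$\{(\nu,p):\nu(\{p\})\in W\}\ \text{ is closed}, \tag{10}$$

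and $\mathcal B(E)$ is compact. Write $\mathcal M=\mathcal M(M)$ and $\mathcal B=\mathcal B(M)$.

**Proposition 6.** *Let $Y_\alpha=Y(1/\alpha,\alpha)$ for $\alpha=1,2,\dots$ Then $\varinjlim_\alpha H^*(Y_\alpha)\cong H^*(\mathcal B)$.*

We prove this locally on $\mathcal M$. Below, neighborhoods are open subsets of $\mathcal M$, while subsets of $\mathcal P$ always carry the $L^2$ topology.

### 5.1. Entropy estimates

For $0\le f\in L^2(M)$, put $\hat f=f/\|f\|_1$ and $s(f)=\int\hat f\log\hat f\ge0$, with $s(0)=0$.

For $0<\beta<4\pi$ we have $\sup_y\int e^{\beta|G(x,y)|}dx<\infty$. Apply the inequality $\int\hat f\psi\le s(f)+\log\int e^\psi$ to $\psi=\beta\int|G(\cdot,y)|\hat f'(y)\,dy$. Jensen's inequality and symmetry give

$$\iint|G(x,y)|f(x)f'(y)\le\|f\|_1\|f'\|_1\Big(\frac1\beta\min\{s(f),s(f')\}+C_\beta\Big). \tag{11}$$

For a fixed finite Borel partition $(\Omega_l)$ of $M$,

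$$\sum_{i,l}\mu_i(\Omega_l)\,s(\mu_i1_{\Omega_l})=S(\mu)+O(1)\quad\text{on }\mathcal P, \tag{12}$$

and every summand is nonnegative. In particular, $\|G\mu\|^2\le CS(\mu)+C$.

Let $\nu\in\mathcal M$, let $\Omega$ be a Borel set with $\nu(\partial\Omega)=0$, and let $\eta>0$. Then $\nu$ has a neighborhood $O$ such that

$$\sum_{i,j}\int_\Omega\int_{M\setminus\Omega}|G|\,\mu_i\mu_j\le\eta S(\mu)+C_\eta\quad\text{on }O\cap\mathcal P. \tag{13}$$

Indeed, take a closed $\delta$-neighborhood $U$ of $\partial\Omega$ with small $\nu$-mass. Its $\mu$-mass is also small for $\mu$ near $\nu$. Pairs at distance at least $\delta$ contribute a bounded amount to (13). All other pairs lie in $U\times U$. By (11) and (12), they contribute at most $C|\mu(U)|\,S(\mu)+C$.

### 5.2. Points outside $\mathcal B$

**Lemma 7.** *If $\nu\notin\mathcal B$, there are a neighborhood $O$ of $\nu$ and $t,L>0$ with $O\cap Y(t,L)=\emptyset$.*

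*Proof.* Since $W$ is closed, we can cover $M$ by finitely many balls whose $\nu$-masses lie outside $W$ and whose boundaries are $\nu$-null. Taking successive differences gives a partition $(\Omega_l)$ with the same two properties. Choose $\theta>1$ and $O$ such that $\theta\mu(\Omega_l)\notin W$ for all $\mu\in O$ and all $l$. Choose $\beta<4\pi$ with $\vartheta:=4\pi/(\beta\theta)<1$.

Fix $l$, and put $m=\mu(\Omega_l)$, $s_i=s(\mu_i1_{\Omega_l})$ and $I(r)=\{i:s_i>r\}$. For every $I$ we have $m_I\cdot Am_I\le(8\pi/\theta)|m_I|$. By (11),

$$\frac12\sum_{i,j} a_{ij}\iint_{\Omega_l^2}G\mu_i\mu_j\le\frac1{2\beta}\int_0^\infty m_{I(r)}\cdot Am_{I(r)}\,dr+C\le\vartheta\sum_im_is_i+C.$$

Sum over $l$, shrink $O$, and use (12) and (13). This gives

$$F_t\ge(1-\vartheta-C\eta-Ct)S-C_\eta\quad\text{on }O\cap\mathcal P\qquad(0\le t\le1).$$

For small $\eta$ and $t$, the right side is bounded below. ∎

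### 5.3. Points of $\mathcal B$

Let $D\subset\mathbb R^2$ be a disc centered at $0$, of radius less than $\frac12$, and let $\Pi\ni0$ be a closed half-plane. Extend $0\le f\in L^2(D)$ by zero. At each pair of points symmetric about $\partial\Pi$, the *polarization* $f^\Pi$ places the larger value of $f$ in $\Pi$ and the smaller value outside $\Pi$.

Polarization has the following standard properties. It preserves the distribution function and support in $D$. It is nonexpansive in $L^2$ and jointly continuous in $(f,\Pi)$. It fixes radial nonincreasing functions. When applied to both arguments, it does not decrease

$$\mathcal E(f,f')=\iint\log\frac1{|z-z'|}\,f(z)f'(z')\,dz\,dz'.$$

Van Schaftingen [18] proved that there is one sequence $\Pi_1,\Pi_2,\dots$ such that $f^{\Pi_1\cdots\Pi_j}\to f^*$ in $L^2$ for every $f$. Here $f^*$ is the symmetric decreasing rearrangement.

Realize the $j$-th polarization continuously, by translating a half-plane from a position containing $D$ to $\Pi_j$. Concatenate these paths on time intervals accumulating at $1$. After stage $j$, the distance to $f^*$ is at most $\|f^{\Pi_1\cdots\Pi_j}-f^*\|_2$. Together with nonexpansiveness, this gives joint continuity at time $1$. We obtain:

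**(P)** *There is a homotopy of $\{0\le f\in L^2(D)\}$ from the identity to $f\mapsto f^*$ that preserves distribution functions, and along which $\mathcal E(f,f')$ never falls below its initial value.*

**Lemma 8.** *Let $\nu\in\mathcal B$, let $O$ be a neighborhood of $\nu$, and let $t,L>0$. Then $O\cap Y(t,L)\neq\emptyset$. Moreover, there are a neighborhood $O'\subset O$ of $\nu$ and $L'>L$ such that every compact subset of $O'\cap Y(t/2,L')$ is contractible in $O\cap Y(t,L)$.*

*Proof.* Choose $p$ with $\sigma=\nu(\{p\})\in W$. Put $\Lambda_t(\tau)=8\pi|\tau|-\tau\cdot A_t\tau$. Since $t>0$, this function is negative somewhere on the box $[0,\sigma]$. It is concave in each variable, so it is negative at a vertex $\sigma_I$.

Choose a small isothermal disc $D$ centered at $p$ with $\nu(\partial D)=0$. Then choose a small convex neighborhood $O'$ of $\nu$. We can arrange that, for some $c>0$:

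1. $\Lambda_t(\mu(D)_I)\le-c$ for all $\mu\in O'$.
2. Every element of $\mathcal M$ that agrees outside $D$ with an element of $O'$ lies in $O$.

The second condition is possible because redistributing mass within $D$ moves a measure by at most $|\rho|\operatorname{diam}D$ in the Wasserstein distance.

For $\mu\in\mathcal P$, write $\mu_i\,dV_g=f_i\,dz$ on $D$, and define

$$\hat F(\mu)=F_t(\mu1_{M\setminus D})+\sum_i\int_Df_i\log f_i\,dz-\frac1{4\pi}\sum_{i,j}(A_t)_{ij}\,\mathcal E(f_i,f_j).$$

Then $F_t=\hat F-\mathcal I+O(1)$ on $\mathcal P$, where

$$\mathcal I(\mu)=\sum_{i,j}(A_t)_{ij}\int_D\int_{M\setminus D}G\mu_i\mu_j.$$

Since $G$ is bounded below and the entries of $A_t$ are nonnegative, $\mathcal I\ge-C$. So $F_t\le\hat F+C$ on $\mathcal P$.

If $F_{t/2}(\mu)<0$, then $S(\mu)\le\frac12(\kappa+t)\|G\mu\|^2$. Shrinking $O'$ and using (13), we get $\mathcal I(\mu)\le\frac t4\|G\mu\|^2+C$ for such $\mu\in O'$. Since $F_t=F_{t/2}-\frac t4\|G\mu\|^2$, it follows that

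$$\hat F\le-L'+C\quad\text{on }O'\cap Y(t/2,L'),$$

with $C$ independent of $L'>0$. Fix $L'>L+2C$. Any deformation that starts in this set, changes $\mu$ only in $D$, and keeps $\hat F$ at most at its initial value now stays in $O\cap Y(t,L)$.

First apply (P) to all components $f_i$. This deforms $\mu$ to a density $\mu^*$ whose components $f_i$ are radial on $D$.

Next, for $s\ge0$, let $C_s$ replace $f_i(z)$ by $e^{2s}f_i(e^sz)$ for $i\in I$, leaving everything else fixed. Write $m=\mu(D)$. Under $C_s$:

* the entropy term in $\hat F$ increases by $2s|m_I|$;
* for $i,j\in I$, $\mathcal E(f_i,f_j)$ increases by $s\,m_im_j$;
* for $i\in I$ and $j\notin I$, $\mathcal E(f_i,f_j)$ does not decrease, provided the functions are radial.

The last statement is Newton's theorem: for radial functions the kernel may be replaced by $-\log\max(|z|,|z'|)$. Hence, whenever the $f_i$ are radial and $\Lambda_t(m_I)\le-c$,

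$$\hat F(C_s\mu)\le\hat F(\mu)+\frac s{4\pi}\Lambda_t(m_I)\le\hat F(\mu)-\frac{cs}{4\pi}. \tag{14}$$

Since $\mathcal P$ is dense in $\mathcal M$, there is some $\mu\in O'\cap\mathcal P$. Then $C_s\mu^*\in O\cap Y(t,L)$ for large $s$. This proves the first assertion.

Now let $Z\subset O'\cap Y(t/2,L')$ be compact, and fix $\mu_0\in Z$. The continuous function $\hat F$ is bounded on the compact set

$$Z'=\{(1-\theta)\mu^*+\theta\mu_0^*:\ \mu\in Z,\ 0\le\theta\le1\}.$$

Each element of $Z'$ is radial on $D$. By convexity of $O'$, it agrees outside $D$ with an element of $O'$. By (14), $C_sZ'\subset O\cap Y(t,L)$ for some large $s$.

Deform $\mu\in Z$ to $\mu^*$, then to $C_s\mu^*$, and then linearly to $C_s\mu_0^*$. This is the required contraction. ∎

### 5.4. Proof of Proposition 6

The spaces $Y_\alpha$ and their open subsets are metrizable and locally contractible. So their singular and sheaf cohomologies agree.

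Let $j_\alpha:Y_\alpha\to\mathcal M$ be the natural continuous map. Put $\mathcal F^q=\varinjlim_\alpha R^qj_{\alpha*}\mathbb F_2$. The stalk of this sheaf at $\nu$ is

$$\varinjlim_{O\ni\nu,\ \alpha}H^q(O\cap Y_\alpha).$$

By Lemma 7, it vanishes for $\nu\notin\mathcal B$. By Lemma 8 and duality over $\mathbb F_2$, for $\nu\in\mathcal B$ it vanishes when $q>0$ and consists of the constants $\mathbb F_2$ when $q=0$. Thus $\mathcal F^q=0$ for $q>0$. The map from the constant sheaf identifies $\mathcal F^0$ with the constant sheaf on the closed set $\mathcal B$, extended by zero.

On a compact Hausdorff space, sheaf cohomology commutes with direct limits [4, Ch. II]. The direct limit of the Leray spectral sequences [4, Ch. IV] of the maps $j_\alpha$ is therefore

$$H^p(\mathcal M;\mathcal F^q)\Longrightarrow\varinjlim_\alpha H^{p+q}(Y_\alpha).$$

Only the row $q=0$ is nonzero, and it equals $H^p(\mathcal B)$. ∎

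## 6. The topology of $\mathcal B$

**Lemma 9.** *Let $E$ be a circle or a closed surface. Then $H^*(\mathcal B(E))$ is finite-dimensional, and*

$$1-\chi(\mathcal B(E))=1+\sum_{k\ge1}(-1)^k\binom{\chi(E)}k\chi(X_k(\rho)).$$

*Proof.* For $\nu\in\mathcal M(E)$, the set $\operatorname{At}(\nu)=\{p:\nu(\{p\})\in W\}$ has at most $|\rho|/c_0$ points. Let $\tilde{\mathcal B}$ be the set of pairs $(\nu,\beta)$ in which $\beta$ is a probability measure supported in $\operatorname{At}(\nu)$. It is compact by (10).

We use the Vietoris–Begle theorem [4, Ch. II]: a proper surjection of locally compact Hausdorff spaces with acyclic fibers induces an isomorphism on compactly supported cohomology $H_c^*$. The fibers of $\tilde{\mathcal B}\to\mathcal B(E)$ are simplices. So these two spaces have the same cohomology.

Filter $\tilde{\mathcal B}$ by the closed sets $\{\#\operatorname{supp}\beta\le k\}$. Let $\tilde{\mathcal B}_k$ be the stratum where $\#\operatorname{supp}\beta=k$.

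Let $U_k$ be the product of the space of ordered $k$-tuples of distinct points of $E$ with the open $(k-1)$-simplex. The symmetric group $\mathfrak S_k$ acts freely on $U_k$. The quotient is the space of probability measures supported on exactly $k$ points. Consider the closed subset

$$Z_k=\Big\{((p,\beta),\sigma,\nu)\in U_k\times X_k(\rho)\times\mathcal M(E):\ \nu\ge\sum_l\sigma^l\delta_{p_l}\Big\}.$$

There are proper surjections

$$\tilde{\mathcal B}_k\longleftarrow Z_k/\mathfrak S_k\longrightarrow\big(U_k\times X_k(\rho)\big)/\mathfrak S_k.$$

The fibers on the right are convex. The fibers on the left are products of the sets $W\cap[0,\nu(\{p_l\})]$. Each of these is star-shaped about $\nu(\{p_l\})$, because $W+\mathbb R^n_+=W$. Hence the two outer spaces have the same $H_c^*$.

After triangulating $E$, the space on the right is a locally compact semialgebraic set. Its $H_c^*$ is therefore finite-dimensional. With $\chi=\chi(E)$, its compactly supported Euler characteristic is

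$$\frac{\chi(\chi-1)\cdots(\chi-k+1)}{k!}\,(-1)^{k-1}\,\chi(X_k(\rho)).$$

The long exact sequences of the finite filtration now prove the lemma. ∎

**Lemma 10.** *$\mathcal B(M)$ is not acyclic.*

*Proof.* By Lemma 9, $\chi(\mathcal B(S^1))=0$. So $\mathcal B(S^1)$ is not acyclic.

Suppose that $M$ has positive genus. Then $M$ retracts onto a nonseparating simple closed curve. Pushing a measure forward sends each atom to an atom of at least the same mass. So $\mathcal B(S^1)$ is a retract of $\mathcal B(M)$, and the claim follows.

Now identify $M$ with the sphere $\{(z,y)\in\mathbb C\times\mathbb R:|z|^2+y^2=1\}$. The reflection $y\mapsto-y$ acts on $\mathcal B(M)$. Let $\mathcal B^{\rm sym}$ be its fixed set.

Define probability measures on the equator $S^1$ by

$$\omega_{(z,y)}=|z|\,\delta_{z/|z|}+(1-|z|)\,\delta_1,$$

where the first term is zero if $z=0$. They depend continuously on $(z,y)$. Each has an atom of mass at least $\frac12$, and $\omega_x=\delta_x$ for $x$ on the equator. So $\nu\mapsto\int\omega_x\,d\nu(x)$ is continuous and fixes every measure supported on the equator.

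This map sends $\mathcal B^{\rm sym}$ into $\mathcal B(S^1)$. Indeed, let $\nu$ be symmetric, with $\nu(\{x\})=\sigma\in W$. If $x$ is on the equator, the image dominates $\sigma\delta_x$. Otherwise the mirror image of $x$ also carries mass $\sigma$. The image then dominates $2\sigma\,\omega_x$, which has an atom of mass at least $\sigma$.

Thus $\mathcal B(S^1)$ is a retract of $\mathcal B^{\rm sym}$, and $\mathcal B^{\rm sym}$ is not acyclic.

Smith's theorem [5, Ch. III, §7] states that the fixed set of an involution on a compact Hausdorff space that is mod $2$ Čech acyclic is again mod $2$ Čech acyclic. It needs no dimension hypothesis, since compact spaces are finitistic. Hence $\mathcal B(M)$ is not acyclic. ∎

**Proof of Theorem 1(c) and (d).** Let $\rho\notin\Sigma_A$. By Proposition 5, the direct system $H^*(Y_\alpha)$ is eventually constant. By Proposition 6, $H^*(Y_\alpha)\cong H^*(\mathcal B)$ for large $\alpha$. Hence $d_\rho=1-\chi(\mathcal B)$, and Lemma 9 gives (3).

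If (1) had no solution, Proposition 5 would make $\mathcal B$ acyclic. This contradicts Lemma 10. ∎

## 7. Proof of Theorem 2

Under (C), $q$ is concave on the simplex $\{|\sigma|=1\}$. It is also nonnegative and homogeneous of degree one. So it is concave, superadditive and nondecreasing on $\mathbb R^n_+$.

*The degree.* It follows that $W=\{q\ge1\}$ is convex. Hence $X_k(\rho)$ is convex, and it is nonempty exactly when $q(\rho)\ge k$. For $N<q(\rho)<N+1$, the right side of (3) is

$$\sum_{k=0}^N(-1)^k\binom{\chi(M)}k=\binom{N-\chi(M)}N,$$

which is (2).

*The exceptional set.* If $q(\sigma)=1$, then $\nabla q(\sigma)=\xi(\sigma)/(4\pi|\sigma|)$. Concavity and homogeneity give

$$\xi(\sigma)\cdot\tau\ge4\pi|\sigma|\,q(\tau)\qquad(\tau\in\mathbb R^n_+). \tag{15}$$

In particular $\xi(\sigma)\ge0$. For $\rho\in\Gamma_N$, the star with $N$ edges of equal length and mass $\rho/N$ at each leaf is therefore balanced. So $\Gamma_N\subset\Sigma_A$.

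Conversely, take a balanced tree of total mass $\rho$. Every edge has $q(\sigma^e)=1$, so superadditivity excludes branching away from the root. The tree thus consists of $N\ge1$ paths from the root. Let $\tau^j$ be the mass of path $j$, excluding the root. Then $q(\tau^j)=1$, and so $q(\rho)\ge N$.

Put $\lambda_j=4\pi\sum\ell_e|\sigma^e|>0$, summed over the edges of path $j$, and let $v_j$ be the leaf of that path. By (4) and (15),

$$\gamma\cdot\tau^j=\lambda_j,\qquad\gamma\cdot\tau\ge\phi(v_j)\cdot\tau\ge\lambda_j\,q(\tau)\quad(\tau\in\mathbb R^n_+).$$

Taking $\tau=\tau^{j'}$ shows that all the $\lambda_j$ are equal. Taking $\tau=\rho$ and using (5) gives $N\lambda_1\ge\lambda_1q(\rho)$. Hence $\rho\in\Gamma_N$. Solvability off $\bigcup\Gamma_N$ now follows from Theorem 1(c).

*(H1) and (H2) imply (C).* By the Perron–Frobenius theorem, the largest eigenvalue $\lambda$ of $A$ is simple and has a positive eigenvector. For large $s$, the matrix $A^{-1}+s\,\mathrm{Id}$ has nonnegative entries and has the same positive eigenvector. So $1/\lambda$ is the largest eigenvalue of $A^{-1}$. Any other positive eigenvalue of $A$ would give a larger one. Thus $A$ has exactly one positive eigenvalue.

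The vector $y=A^{-1}\mathbf 1$ is nonzero and nonnegative, so $y\cdot Ay=|y|>0$. If $\sum x_i=0$, then $x\cdot Ay=0$. Were $x\cdot Ax>0$, the matrix $A$ would be positive definite on the plane spanned by $x$ and $y$, which is impossible. ∎
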